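\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathpazo}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\reals{{\mathbb R}}
\def\eps{{\varepsilon}}
\def\A{{\mathcal A}}
\def\S{{\mathcal S}}
\DeclareMathOperator{\intr}{int}

\title{The Free Space of a Polyhedral Solid\\
Translating and Rotating in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Q$ be a fixed polyhedral solid, not necessarily convex, that translates
and rotates in $\reals^3$ among $n$ pairwise disjoint convex polytopes of
constant complexity. We prove that the entire space of free placements of $Q$
has complexity $O(n^{5+\eps})$, for any $\eps>0$. To our knowledge, nothing
better than the trivial bound $O(n^6)$ was known, even for convex $Q$. The
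exponent is optimal: we describe a convex polytope with ten facets whose free
space, among $n$ point obstacles, can have $\Omega(n^5)$ vertices. The upper
bound extends to rigid motions in $\reals^d$, where it is $O(n^{f-1+\eps})$ for
$f=d(d+1)/2$ degrees of freedom. The proof regards the free space as a planar
kinetic structure with several time parameters, and charges each of its
vertices to a corner.
\end{abstract}

\section{Introduction}

A \emph{solid} in $\reals^d$ is a finite union $Q=Q_1\cup\dots\cup Q_b$ of convex
polytopes, each with nonempty interior, such that $\intr Q$ is connected. Let $Q$
be a solid in $\reals^3$, and let $A_1,\dots,A_n$ be pairwise disjoint convex
polytopes, called \emph{obstacles}, each with $O(1)$ vertices. Obstacles may be
points, segments, or polygons. A \emph{placement} of $Q$ is a copy $R(Q+x)$, with
$R\in SO(3)$ and $x\in\reals^3$. It is \emph{free} if its interior meets no
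obstacle, and its \emph{contact set} is the set of obstacles that it touches.
The free placements form the \emph{free space}, a subset of a six-dimensional
manifold. The piano movers' problem is to find paths in this set~\cite{SS}.

The free space is bounded by $O(n)$ algebraic \emph{contact surfaces}. Each of
them consists of the placements at which a given feature of $Q$ touches a given
feature of an obstacle. A \emph{vertex} of the free space is a free placement that
is an isolated point of an intersection of contact surfaces. As is customary, we
measure complexity in general position, where no free placement touches more than
six obstacles. Any set of at most six obstacles defines $O(1)$ vertices, and the
number of faces of all dimensions is $O(n^5)$ plus a constant times the number of
vertices (see~\cite{SA}). The complexity is therefore $O(n^6)$, and to improve
this bound one has to count the contact sets of size six. In this paper we
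determine their maximum number, for a fixed solid, up to a factor of $n^\eps$.

\paragraph{Related work.}
For a robot with $f$ degrees of freedom the trivial bound is $O(n^f)$. It can be
attained by robots with infinitely thin parts, for example by an L-shape, made of
two segments, that translates and rotates in the plane~\cite{HOS,SA}. For convex
robots, a saving of almost a factor of $n$ has been established one case at a
time. The free space of a convex polygon of constant complexity has linear
complexity under translations~\cite{KLPS}, and nearly quadratic complexity under
rigid motions~\cite{LS}. Aronov and Sharir~\cite{AS} obtained a nearly quadratic
bound for a convex polytope translating in $\reals^3$. For rigid motions in
$\reals^3$, Koltun~\cite{Ko} gave an $O(n^{4+\eps})$ solution for a segment and
for the Minkowski sum of a segment and a ball. These robots have five degrees of
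freedom, and the bound nearly matches the $\Omega(n^4)$ construction of Ke and
O'Rourke~\cite{KO}. We know of no corresponding result for a polytope with all six
degrees of freedom.

Two other lines of work restrict the question. A \emph{single} connected component
of the free space has complexity $O(n^{f-1+\eps})$, as shown by Halperin and
Sharir~\cite{HS} for $f=3$ and by Basu~\cite{Ba} in general. This does not bound
the number of components. If the \emph{obstacles} are fat and the robot is not
much larger than the smallest of them, then the free space has linear
complexity~\cite{SHO}. We make no such assumption on the obstacles.

The forbidden regions of a solid are fat at small scales, so our problem is also
related to the union of fat objects. Nearly tight bounds for such unions are known
in the plane~\cite{ERS,ABES}, for tetrahedra in $\reals^3$~\cite{ES}, and for
round objects in $\reals^3$ and $\reals^4$~\cite{AEKS}. Our regions are
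six-dimensional, curved, and have sharp edges. The available decompositions of
substructures of curved arrangements do not reach this dimension; see~\cite{AES}.

\paragraph{Our contribution.}
We prove that the free space of any fixed solid in $\reals^3$ has complexity
$O(n^{5+\eps})$, and that it can have $\Omega(n^5)$ vertices for a fixed convex
solid (Corollary~\ref{cor:rigid} and Theorem~\ref{thm:lower}). Thus the bound
known for one component holds for all the components together. The constant of
proportionality depends on $\eps$, on $Q$, and on the number of vertices of an
obstacle. For convex $Q$, it depends on $Q$ only through the number of its facets.

Fixing the rotation and one coordinate of the translation leaves a planar
arrangement of fat convex polygons, which depends on four parameters. We first
study a single such arrangement (Section~\ref{sec:static}). We then prove a lemma
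on the first few elements of linear orders that vary with several parameters
(Section~\ref{sec:orders}). Together these give a bound of $O(N^{k+1+\eps})$ for
$N$ fat polygons that depend on $k$ parameters (Section~\ref{sec:count}). The
application to rigid motions, in any dimension, and the lower bound are in
Section~\ref{sec:free}.

\paragraph{Corner placements.}
Our starting point is the analysis, by Agarwal, Kaplan, Rubin, and
Sharir~\cite{AKRS}, of Voronoi diagrams of moving points under a polygonal
distance function, which develops an approach of Chew~\cite{Ch}. They observe that
once a site and a corner of the polygon are fixed, the other contacts are
described by a lower envelope of functions of time alone. Events at a corner are
therefore few, and they charge the remaining flip events to corners, by sliding the
polygon and by following short paths in the diagram.

We also fix a corner, and read the other contacts off envelopes over the parameter
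space alone. With several parameters, however, a vertex cannot be slid to a corner
without losing contacts. We therefore charge it to a corner that may be some
distance away. The main geometric step is to choose this corner so that the
distance can be recovered, accurately enough, from two further corners picked at
random from suitable lists. The choice follows the familiar rule of charging the
lighter side, and is in the spirit of the hierarchical arguments used for planar
unions of fat objects~\cite{ABES}. The lemma on orders plays the role of shallow
cuttings~\cite{Ma} and of the bounds on overlays of bivariate and trivariate
envelopes~\cite{ASS,KS}. Its proof uses the polynomial partitions of Guth and
Katz~\cite{GK}, with constant degree, as in Solymosi and Tao~\cite{ST}.

\section{Chords and corners of fat objects}
\label{sec:static}

In this section nothing moves.

\paragraph{Some notations.}
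Fix constants $c\ge2$, $D\ge1$, and $0<\theta<\pi/2$, and put
\[
C=1+1/\sin\theta,\qquad M=8CD,\qquad \Lambda=M^4,\qquad \eta=1/(2M^3).
\]
An \emph{object} is a compact convex set $P\subset\reals^2$, possibly empty,
together with at most $c$ points, its \emph{corners}, and at most $c$ lines, its
\emph{side lines}. A corner need not lie in $P$. Corners are labeled, and are
counted separately even if they coincide. A \emph{chord} of $P$ is a nonempty
intersection of $P$ with a line. We call $P$ \emph{fat} if the following holds.
\begin{itemize}
\item[(F)] Every chord of length less than $1$ either consists of a single corner,
or is seen at an angle of at least $\theta$ from a corner that is not on its line.
\end{itemize}

\begin{lemma}\label{lem:chord}
Let $I\subset\ell$ be a chord of a fat object, with $|I|<1$. The object has a
corner $b$ with the following properties.
\begin{itemize}
\item[(a)] $|b-z|\le C|I|$ for every $z\in I$.
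\item[(b)] If $o\in\ell\setminus I$, and the endpoints of $I$ are at distances
$\alpha\le\beta$ from $o$, then $\alpha/C\le|b-o|\le C\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $b$ be the corner given by (F). The case $I=\{b\}$ is trivial. Otherwise, by
the law of sines, both endpoints of $I$, and hence all its points, are within
$|I|/\sin\theta$ of $b$. This gives (a) and the upper bound in (b). For the lower
bound, let $o$ be the origin, let $I=[\alpha,\beta]$ lie on the positive $x$-axis,
and write $b=(x,y)$. We may assume that $x<\alpha$. Then $b$ sees $I$ at an angle
whose tangent is at most $|y|/(\alpha-x)$. Hence
$\alpha\le x+|y|\cot\theta\le|b-o|/\sin\theta$.
\end{proof}

\paragraph{Critical points.}
Consider a finite family of fat objects, a point $v$, and the set $T$ of objects
that contain $v$. A corner of an object of $T$ is a \emph{contact corner}. We say
that $v$ is \emph{critical} if
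\begin{itemize}
\item[(C1)] $1\le|T|\le c$,
\item[(C2)] every object of $T$ has a side line through $v$, and
\item[(C3)] the distance $s$ from $v$ to the nearest contact corner is at most $D$.
\end{itemize}
For the rest of the section we fix a critical point $v$, and a side line through
$v$ for each object of $T$. There are at most $c^2$ contact corners.

Let $\ell$ be a line through $v$, and let $I$ be the chord on $\ell$ of an object
of $T$. Either $|I|\ge1\ge s/D$, or Lemma~\ref{lem:chord}(a) gives $s\le C|I|$. In
both cases
\begin{equation}\label{eq:long}
|I|\ge s/M .
\end{equation}
For $o\in\ell$, let $w(o)$ be the number of objects that have a chord on $\ell$
contained in the open segment $ov$. By Lemma~\ref{lem:chord}(b), applied at $v$,
\begin{equation}\label{eq:w}
\text{if $|o-v|<1$, each object counted in $w(o)$ has a corner within $C|o-v|$ of $v$.}
\end{equation}

\paragraph{Marks.}
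The \emph{foot} of a point on $\ell$ is its orthogonal projection onto $\ell$. Let
$a,p,q$ be points, and let $o$ be the foot of $p$. The \emph{lengths} of the tuple
$(\ell,a,p,q)$ are the four numbers
\[
1,\qquad |p-o|,\qquad |p-a|,\qquad |p-q| .
\]
Its \emph{marks} are $o$ and the points of $\ell$ at distance $x(1+\eta)^i$ from
$o$, where $x$ is one of the lengths and $i$ is an integer with
$(1+\eta)^{|i|}\le2\Lambda$. A tuple has $O(1)$ marks, and they are defined
without reference to $v$. If $v\in\ell$, we say that the tuple \emph{pins} $v$ if,
for every object of $T$, its chord on $\ell$ contains a mark.

\begin{lemma}\label{lem:marks}
Suppose that $v\in\ell$ and $|p-v|\le2M^2s$.
\begin{itemize}
\item[(a)] Let $I$ be the chord on $\ell$ of an object of $T$. Suppose that
$o\notin I$, and that the endpoints of $I$ are at distances $\alpha\le\beta$ from
$o$. If one of the lengths $x$ satisfies $\alpha\le\Lambda x$ and
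$\beta\ge x/\Lambda$, then $I$ contains a mark.
\item[(b)] If one of the lengths lies in $[s/M,\,M^2s]$, then $(\ell,a,p,q)$ pins $v$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) we have $0<\alpha\le|o-v|\le2M^2s$, so \eqref{eq:long} gives
$\beta\ge\alpha+s/M\ge(1+\eta)\alpha$. Choose
$y\in[\alpha,\beta]\cap[x/\Lambda,\Lambda x]$. It lies in a subinterval
$[y',(1+\eta)y']$ of $[\alpha,\beta]$. This subinterval contains a number
$x(1+\eta)^i$, which is within a factor of $2\Lambda$ of $x$. This proves (a).

For (b), a chord that contains $o$ contains a mark. Any other chord has
$\alpha\le2M^2s\le\Lambda x$ and $\beta\ge s/M\ge x/\Lambda$, so (a) applies.
\end{proof}

\paragraph{Choosing a corner.}
We use three orders on the set of all corners. Ties, and the corners that a
definition leaves unordered, are ordered by a fixed indexing.
\begin{itemize}
\item The order $\prec_a$ lists the corners by increasing distance from $a$.
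\item The order $\prec^+_{a,p}$ begins with the corners $b$ that satisfy
$|b-p|\ge|a-p|$, by increasing distance from $a$.
\item The order $\prec^-_{a,p}$ begins with the corners $b$ that satisfy
$|b-p|\le M|a-p|$, by decreasing distance from $p$.
\end{itemize}
The \emph{gates} of $(\ell,a,p)$ are the at most four points of $\ell$ whose
distance from the foot $o$ of $p$ is $|a-p|$ or $2C\max\{|a-p|,|p-o|\}$.

The next lemma is the core of the argument. It says that $v$ can be pinned from
some contact corner $a$ with the help of at most two more corners, $p$ and $q$. A
constant fraction of an initial segment of an order can serve as $p$, and
similarly for $q$. Moreover, the length of each of these initial segments bounds
the number of chords that separate $v$ from a known point.

\begin{lemma}\label{lem:choice}
There is an object of $T$, with a side line $\ell\ni v$ and a corner $a$, for
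which either $(\ell,a,a,a)$ pins $v$, or there are an integer $K\ge1$ and a set
$G$ of at least $K/c^2$ corners with the following properties.
\begin{itemize}
\item[(i)] The foot $o_a$ of $a$ satisfies $w(o_a)\le4K$, and $G$ is among the
first $4K$ corners in $\prec_a$.
\item[(ii)] For each $p\in G$, either $(\ell,a,p,p)$ pins $v$, or there is a set
$G_p$ of $L$ corners, with $1\le L\le2K$, such that
\begin{itemize}
\item $G_p$ is among the first $4K$ corners in $\prec_a$, and among the first $2L$
corners in one of $\prec^+_{a,p}$ and $\prec^-_{a,p}$;
\item some gate $g$ of $(\ell,a,p)$ satisfies $w(g)\le2L$; and
\item $(\ell,a,p,q)$ pins $v$ for every $q\in G_p$.
\end{itemize}
\end{itemize}
\end{lemma}

\begin{proof}
Once $a$ is chosen, $\ell$ is the fixed side line of the object that owns $a$. Let
$a_0$ be a contact corner at distance $s$ from $v$, and let $N(x)$ be the number
of corners within distance $x$ of $a_0$.

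\smallskip
\noindent\textbf{Case 1: $s=0$ or $s\ge1/M^2$.}
Take $a=a_0$. If $s=0$ then $v$ is itself a mark. Otherwise the length $1$ lies in
$[s/M,M^2s]$. In both cases $(\ell,a,a,a)$ pins $v$. From now on $0<s<1/M^2$.

\smallskip
\noindent\textbf{Case 2: $N(M^2s)\ge2N(s/2)$.}
Take $a=a_0$ and $K=N(M^2s)$, and let $G$ consist of the corners whose distance
from $a$ lies in $(s/2,M^2s]$. Then $|G|\ge K/2$, and $G$ is among the first $K$
corners in $\prec_a$. Since $|o_a-v|\le s$, \eqref{eq:w} gives
$w(o_a)\le N((C+1)s)\le K$. By Lemma~\ref{lem:marks}(b), $(\ell,a,p,p)$ pins $v$
for every $p\in G$.

\smallskip
\noindent\textbf{Case 3: $N(M^2s)<2N(s/2)$.}
Put $K=N(s/2)$. For each of the $K$ corners $p$ within $s/2$ of $a_0$, we select a
contact corner $a$ for which $w(o_a)\le4K$, the corner $p$ is among the first $4K$
in $\prec_a$, and (ii) holds for $p$. Some contact corner is then selected by at
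least $K/c^2$ corners $p$, and these form $G$.

Fix $p$, and note that $s/2\le|p-v|\le3s/2$. The \emph{radius} of a corner is its
distance from $p$. Fewer than $2K$ corners have radius at most $Ms$.

\smallskip
\noindent\emph{The selection.}
If some contact corner has radius in $[s/M,Ms]$, select it. Then $(\ell,a,p,p)$
pins $v$ by Lemma~\ref{lem:marks}(b), and only (i) needs checking.

Otherwise, let $r^-$ be the largest radius of a contact corner that is below
$s/M$. It exists because $a_0$ has radius at most $s/2$. Let $r^+$ be the smallest
radius of a contact corner that is above $Ms$, with $r^+=\infty$ if there is none.
Let $L$ be the number of corners with radius in $[r^-,Ms]$, and let $L'$ be the
number with radius in $(Ms,Mr^+]$. Then $1\le L<2K$. If $r^+\ge1/2$ or $L'\ge L$,
select a contact corner of radius $r^-$; we call this the \emph{inner} choice.
Otherwise select one of radius $r^+$, the \emph{outer} choice.

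\smallskip
\noindent\emph{Property (i).}
Suppose first that $|a-p|\le Ms$. The corners that precede $p$ in $\prec_a$ are
within $(2M+1)s$ of $a_0$. Also $|o_a-v|\le|a-v|\le(M+2)s<1$, so by \eqref{eq:w}
each object counted in $w(o_a)$ has a corner within $(C(M+2)+1)s$ of $a_0$. Both
distances are at most $M^2s$, so both counts are below $2K$.

The remaining possibility is the outer choice. Here fewer than $2K+L'<4K$ corners
have radius at most $Mr^+$. A corner of radius at most $Ms$ is within $2r^+$ of
$a$, so its predecessors in $\prec_a$ have radius at most $3r^+$. Hence
\begin{equation}\label{eq:outer}
\text{every corner of radius at most $Ms$ is among the first $4K$ in $\prec_a$.}
\end{equation}
This applies in particular to $p$. Also $|o_a-v|\le2r^+<1$, so each object counted
in $w(o_a)$ has a corner of radius at most $2Cr^++3s/2\le Mr^+$. Thus $w(o_a)<4K$.

\smallskip
\noindent\emph{A criterion for pinning.}
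It remains to prove (ii) for the inner and outer choices. Let $o$ be the foot of
$p$, and put $h=|p-o|$. If $h\ge s/M$ then $(\ell,a,p,p)$ pins $v$ by
Lemma~\ref{lem:marks}(b), so assume that $h<s/M$. Parametrize $\ell$ with $o$ at
$0$ and $v$ at $x_v>0$. Then $s/4\le x_v\le3s/2$. We claim that
\begin{equation}\label{eq:crit}
\text{$(\ell,a,p,q)$ pins $v$ if it has a length $x^-\in[r^-,Ms]$
and a length $x^+\in[s,2Mr^+]$.}
\end{equation}
Let $I=[\alpha,\beta]$ be the chord of an object of $T$, with $o\notin I$, so that
$0<\alpha\le x_v\le\beta$. We apply Lemma~\ref{lem:marks}(a). If $|I|\ge1$, we use
the length $1$. Otherwise let $b$ be the contact corner given by
Lemma~\ref{lem:chord}. Its radius is either at most $r^-$ or at least $r^+$. In
the first case $\alpha\le C(r^-+h)$ and $\beta\ge s/4$, and we use the length
$\max\{x^-,h\}$. In the second case $\beta\ge(r^+-h)/C\ge r^+/M$ and
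$\alpha\le3s/2$, and we use the length $x^+$. This proves \eqref{eq:crit}.

\smallskip
\noindent\emph{Property (ii) for the inner choice.}
Here $x^-=|a-p|=r^-$ is one of the lengths. If $r^+\ge1/2$ we can take $x^+=1$,
and $(\ell,a,p,p)$ pins $v$.

Otherwise $L'\ge L$. Among the corners of radius greater than $Ms$, let $G_p$
consist of the first $L$ in $\prec_a$. A predecessor in $\prec_a$ of a member of
$G_p$ either belongs to $G_p$ or has radius at most $Ms$. Hence $G_p$ is among the
first $4K$ corners in $\prec_a$, and among the first $2L$ in $\prec^+_{a,p}$. At
least $L$ corners of radius greater than $Ms$ lie within $Mr^++r^-$ of $a$. So
every $q\in G_p$ has radius in $(Ms,2Mr^+]$, and \eqref{eq:crit} applies with
$x^+=|p-q|$.

Let $g$ be the gate at position $2C\max\{r^-,h\}$, which is less than
$s/4\le x_v$. By Lemma~\ref{lem:chord}(b), an object counted in $w(g)$ has a
corner $b$ with $2\max\{r^-,h\}\le|b-o|\le Cx_v$. The radius of $b$ lies in
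$[r^-,Ms]$, so $w(g)\le L$.

\smallskip
\noindent\emph{Property (ii) for the outer choice.}
Here $x^+=|a-p|=r^+$ is one of the lengths. Let $G_p$ consist of the $L$ corners
with radius in $[r^-,Ms]$. For $q\in G_p$, \eqref{eq:crit} applies with
$x^-=|p-q|$. The set $G_p$ is among the first $4K$ corners in $\prec_a$, by
\eqref{eq:outer}, and among the first $L+L'<2L$ in $\prec^-_{a,p}$.

Let $g$ be the gate at position $r^+$, so that $x_v<r^+<1$. By
Lemma~\ref{lem:chord}(b), an object counted in $w(g)$ has a corner $b$ with
$2s/M\le x_v/C\le|b-o|\le Cr^+$. The radius of $b$ lies in $[r^-,Mr^+]$, so
$w(g)\le L+L'<2L$.
\end{proof}

\section{Kinetic orders}
\label{sec:orders}

We now let the data depend on a parameter $t\in\reals^k$, which we think of as
multi-dimensional time. A semi-algebraic set has \emph{complexity} at most
$\kappa$ if it is a Boolean combination of sign conditions on at most $\kappa$
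polynomials of degree at most $\kappa$. By quantifier elimination~\cite{BPR}, a
set that is defined from such sets by a first-order formula of bounded length has
bounded complexity. We use this without further comment.

A \emph{kinetic order} of complexity $\kappa$, on a finite set of \emph{items},
assigns to each $t\in\reals^k$ a linear order $\prec_t$, so that
$\{t\mid a\prec_tb\}$ has complexity at most $\kappa$ for every pair $a,b$. No
continuity is required.

\paragraph{Polynomial partitions.}
We need two known facts. Let $k\ge1$. For a nonzero polynomial $F$ on $\reals^k$,
with zero set $Z(F)$, call the connected components of $\reals^k\setminus Z(F)$
its \emph{cells}.
\begin{itemize}
\item[(P1)] For every finite multiset $X\subset\reals^k$ and every $\Delta\ge1$,
there is a nonzero polynomial of degree at most $\Delta$ that has at most
$C_0\Delta^k$ cells, each containing at most $C_0|X|/\Delta^k$ points of $X$. Here
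$C_0$ depends only on $k$. (See~\cite{GK}. The proof, by repeated ham-sandwich
cuts, is the same for multisets.)
\item[(P2)] The zero set of a nonzero polynomial of degree at most $\kappa$ meets
at most $C_1\Delta^{k-1}$ cells of any nonzero polynomial of degree at most
$\Delta$. Here $C_1$ depends only on $k$ and $\kappa$. (See~\cite{BB} or
\cite[Theorem~A.2]{ST}.)
\end{itemize}

\begin{lemma}\label{lem:restrict}
Consider $h$ kinetic orders of complexity $\kappa$ over $\reals^k$, on a set of at
most $m$ items, and let $1\le K\le m$. For $Y\subset\reals^k$, let $\S(Y)$ be the
set of items that are among the first $K$ in at least one of the orders, at some
point of $Y$. Then every finite multiset $X\subset\reals^k$ has a sub-multiset
$X'$ with
\[
|X'|=\Omega\bigl((K/m)^{k+\eps}|X|\bigr)\qquad\text{and}\qquad|\S(X')|=O(K).
\]
The constants depend only on $k$, $h$, $\kappa$, and $\eps>0$.
\end{lemma}

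\begin{proof}
We use induction on $k$. For $k=0$ take $X'=X$. Let $k\ge1$, let $\Delta$ be a
large constant, to be fixed below, and apply (P1) to $X$.

Consider one of the orders. For an item of $\S(X)$, record the set of cells $\tau$
such that the item is among the first $K$ at some point of $X\cap\tau$. Group the
items by this set. There are at most $2^{C_0\Delta^k}$ groups.

Let $\Gamma$ be a group with more than $4K$ items, and let $\tau$ be one of its
cells. Call a pair of items of $\Gamma$ \emph{stable} if their relative order is
the same throughout $\tau$, and assign each stable pair to its later item. That
item is among the first $K$ somewhere in $\tau$, so it is assigned fewer than $K$
pairs. Hence there are at most $K|\Gamma|\le\frac12\binom{|\Gamma|}2$ stable pairs.
If a pair is not stable then $\tau$, being connected, meets the zero set of one of
the at most $\kappa$ nonzero polynomials that define the order of the pair. By
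(P2), a given pair is unstable in at most $\kappa C_1\Delta^{k-1}$ cells. Double
counting shows that $\Gamma$ has at most $2\kappa C_1\Delta^{k-1}$ cells.

Summing over all the groups, large and small, and over the orders, we get
\[
\sum_\tau|\S(X\cap\tau)|\le2h\kappa C_1\Delta^{k-1}|\S(X)|+C_\Delta K,
\]
where $C_\Delta$ is a constant that depends on $\Delta$. If $|\S(X)|>C_2K$, for a
large enough constant $C_2=C_2(\Delta)$, then the right-hand side is at most
$3h\kappa C_1\Delta^{k-1}|\S(X)|$.

Suppose that $|\S(X)|>C_2K$ and that at least half of $X$ lies in the cells. The
cells with at least $|X|/(4C_0\Delta^k)$ points contain at least $|X|/4$ points in
total, so there are at least $\Delta^k/(4C_0)$ of them. One of them, $\tau$,
satisfies $|\S(X\cap\tau)|\le|\S(X)|/r$, where $r=\Delta/(12h\kappa C_0C_1)$. We
fix $\Delta$ so large that $r>1$ and $4C_0\Delta^k\le r^{k+\eps}$, and we take
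$C_2\ge r$. Then $|X\cap\tau|\ge r^{-(k+\eps)}|X|$. We replace $X$ by $X\cap\tau$
and repeat, with a new polynomial, for as long as possible.

After $j$ rounds we have a multiset $X_j$ with
\[
|X_j|\ge r^{-j(k+\eps)}|X|,\qquad|\S(X_j)|\le m/r^j,\qquad r^j\le m/K .
\]
If the process stops because $|\S(X_j)|\le C_2K$, we take $X'=X_j$. Otherwise at
least half of $X_j$ lies in the zero set of the current polynomial $F$. After a
linear change of coordinates, every line parallel to the last axis meets $Z(F)$ in
at most $\Delta$ points. So $Z(F)$ is covered by the graphs of $\Delta$
semi-algebraic functions on $\reals^{k-1}$, of complexity bounded in terms of
$\Delta$ and $k$. One of these graphs contains at least $|X_j|/(2\Delta)$ points of $X_j$.

Pull the orders back to $\reals^{k-1}$ along this graph, and keep only the items
of $\S(X_j)$. This does not change the first $K$ items at any point of $X_j$. The
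induction hypothesis yields $X'$ with $|\S(X')|=O(K)$ and
\[
|X'|=\Omega\bigl((Kr^j/m)^{k-1+\eps}|X_j|\bigr)
=\Omega\bigl((K/m)^{k+\eps}|X|\bigr).\qedhere
\]
\end{proof}

\paragraph{Orders along a line.}
A line $\ell$ and a point $o\in\ell$ define four orders on a family of objects.
Choose one of the two directions of $\ell$, and call it ``right.'' The first order
begins with the objects whose chord on $\ell$ contains $o$, by decreasing right
endpoint. The second begins with the objects whose chord lies strictly to the
right of $o$, by increasing left endpoint. The other direction gives two more
orders. Ties and the remaining objects are ordered by index. We call these the
\emph{orders at $o$}.

\begin{lemma}\label{lem:line}
Let $v\in\ell$ be a critical point, and let $o\in\ell$. Every object of $T$ is
among the first $c+w(o)$ in one of the orders at $o$. If its chord contains $o$,
it is among the first $c$.
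\end{lemma}

\begin{proof}
Direct $\ell$ so that $v$ is not to the left of $o$. If the chord of the object
contains $o$, then all its predecessors in the first order contain $v$, so they
belong to $T$. Otherwise, each of its predecessors in the second order has a chord
with left endpoint in $(o,v]$. Such a chord either contains $v$ or lies in the
open segment $ov$.
\end{proof}

\section{Bounding the number of events}
\label{sec:count}

A \emph{kinetic family} consists of $N$ objects $P_1(t),\dots,P_N(t)$ that are fat
for every $t\in\reals^k$. We require that each object, each of its $c$ labeled
corners, and each of its $c$ labeled side lines depend on $t$ semi-algebraically,
with bounded complexity. A labeled corner or line may be missing for some values
of $t$. An \emph{event} is a pair $(t,v)$ such that $v$ is critical for the family
at time $t$. We wish to count the distinct sets $T$ that occur at events, so we
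select one event for each such set. From now on, ``event'' means a selected event.

The \emph{items} are the $N$ objects and the $cN$ labeled corners. An order on the
objects, or on the corners present at time $t$, is extended to all the items by
putting the others last. Suppose that we fix the labels, and the owning objects,
of $\ell$, $a$, $p$, and $q$. Then the feet, marks, and gates depend
semi-algebraically on $t$. Hence $\prec_a$, $\prec^\pm_{a,p}$, and the orders at
each of these points are kinetic orders of bounded complexity. (At times when the
defining data are missing, we use the order by index.)

To \emph{restrict} a set of events, with parameter $K$, is to apply
Lemma~\ref{lem:restrict} to the multiset of their times and to keep the events
that correspond to $X'$. The resulting set $\S(X')$ of $O(K)$ items is the
\emph{pool}. An item that is among the first $K$ in an order remains so when other
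items are discarded. Thus a later restriction can be carried out within the
current pool.

\paragraph{The number of pinned events.}

\begin{lemma}\label{lem:pinned}
Let $E$ be a set of events that are all pinned by the same labeled tuple
$(\ell,a,p,q)$, and whose sets $T$ are contained in a common set of $m$ items.
Then $|E|=O(m^{k+\eps})$.
\end{lemma}

\begin{proof}
We may assume that $m\ge c$. Restrict $E$ with parameter $c$, using the orders at
all the $O(1)$ marks. We keep $\Omega(|E|/m^{k+\eps})$ events, and the pool has
size $O(1)$. By Lemma~\ref{lem:line}, the pool contains the set $T$ of each
remaining event. These sets are distinct, so only $O(1)$ events remain.
\end{proof}

\paragraph{The number of events charged to a corner.}
Apply Lemma~\ref{lem:choice} to each event, and \emph{charge} the event to the
resulting pair $(\ell,a)$. Since $\ell$ and $a$ belong to the same object, there
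are at most $c^2N$ labeled pairs.

\begin{lemma}\label{lem:charged}
At most $O(N^{k+\eps}\log^2N)$ events are charged to one labeled pair $(\ell,a)$.
\end{lemma}

\begin{proof}
The events pinned by $(\ell,a,a,a)$ are counted by Lemma~\ref{lem:pinned}. Each
other event comes with a number $K=O(N)$ and a set $G$. At the cost of a factor of
$O(\log N)$, we consider a set $E$ of such events whose numbers $K$ agree up to a
factor of $2$. Let $K$ now denote the largest of these numbers.

Restrict $E$ with parameter $4K+c$, using $\prec_a$ and the orders at the foot of
$a$. We keep $\Omega((K/N)^{k+\eps}|E|)$ events, and we get a pool $\A_1$ of size
$O(K)$. By Lemmas~\ref{lem:choice} and~\ref{lem:line}, $\A_1$ contains the sets
$T$, $G$, and $G_p$ of every remaining event. Each set $G$ has $\Omega(K)$
members, so some corner $p\in\A_1$ belongs to $G$ for a constant fraction of the
remaining events. Fix $p$, and let $E_1$ be the set of these events. It suffices to
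show that $|E_1|=O(K^{k+\eps}\log N)$.

By Lemma~\ref{lem:pinned}, applied within $\A_1$, only $O(K^{k+\eps})$ events of
$E_1$ are pinned by $(\ell,a,p,p)$. Each other event comes with a set $G_p$ of size
$L\le2K$. At the cost of another factor of $O(\log N)$, we consider a set $E_2$ of
such events whose numbers $L$ agree up to a factor of $2$. Let $L$ denote the
largest of these numbers.

Restrict $E_2$ within $\A_1$, with parameter $2L+c$, using $\prec^\pm_{a,p}$ and
the orders at the gates. We keep $\Omega((L/K)^{k+\eps}|E_2|)$ events, and we get a
pool $\A_2$ of size $O(L)$ that contains their sets $T$ and $G_p$. Some corner
$q\in\A_2$ belongs to $G_p$ for a constant fraction of these events, all of which
are then pinned by $(\ell,a,p,q)$. By Lemma~\ref{lem:pinned}, applied within
$\A_2$, their number is $O(L^{k+\eps})$. Therefore
$|E_2|=O((K/L)^{k+\eps}L^{k+\eps})=O(K^{k+\eps})$, as required.
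\end{proof}

Summing over the pairs $(\ell,a)$, and absorbing the logarithms into $N^\eps$, we
arrive at the main result of this section.

\begin{theorem}\label{thm:kinetic}
In a kinetic family of $N$ fat objects over $\reals^k$, the number of distinct sets
$T$ that occur at events is $O(N^{k+1+\eps})$, for any $\eps>0$. The constant
depends on $\eps$, $k$, $c$, $D$, $\theta$, and the semi-algebraic complexity of
the objects.
\end{theorem}

\section{The free space of a moving solid}
\label{sec:free}

\subsection{The upper bound}

We work in the frame of the solid, so that $Q$ only translates and the obstacles
move. The argument is the same in every dimension $d\ge2$. Let
$Q=Q_1\cup\dots\cup Q_b$ be a solid in $\reals^d$, scaled to have diameter at most
$1$, and suppose that each $Q_j$ contains a ball of radius $\rho$. Let
$A_1(y),\dots,A_n(y)$ be convex polytopes with $O(1)$ vertices each, which depend
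on $y\in\reals^m$ semi-algebraically, with bounded complexity, and are pairwise
disjoint for every $y$. A placement $(y,x)$ is free if $\intr(Q+x)$ meets no
$A_i(y)$. Its contact set consists of the indices $i$ for which $A_i(y)$ meets
$Q+x$.

Put $B_{ij}(y)=A_i(y)-Q_j$, a full-dimensional convex polytope with $O(1)$ facets.
The piece $Q_j+x$ meets $A_i(y)$ if and only if $x\in B_{ij}(y)$, and its interior
meets $A_i(y)$ if and only if $x\in\intr B_{ij}(y)$. So at a free placement, $x$
lies on the boundary of every $B_{ij}(y)$ that contains it. We drop $y$ from the
notation when it is fixed. A \emph{ridge} is a face of dimension $d-2$.

\paragraph{Contacts near a ridge.}
The next lemma is the only place where we use the disjointness of the obstacles.

\begin{lemma}\label{lem:ridge}
If a free placement $(y,x)$ touches at least three obstacles, then $x$ is within
distance $4$ of a ridge of some $B_{ij}$ that contains $x$.
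\end{lemma}

\begin{proof}
Suppose not, and let $x\in B_{ij}$. Then $x$ lies on a facet $F$ of $B_{ij}$ that
contains the $(d-1)$-ball of radius $4$ about $x$. Let $\nu$ be the outer unit
normal of $F$. We have $F=F_1-F_2$, where $F_1$ is the face of $A_i$ that maximizes
$\nu$, and $F_2$ is the face of $Q_j$ that minimizes $\nu$. Pick $z\in F_2$, and
put $g=x+z$. Since $F_2$ lies within distance $1$ of $z$, a comparison of support
functions shows that $F_1$ contains the $(d-1)$-ball of radius $3$ about $g$.

The solid $Q+x$ contains $g$ and has diameter at most $1$. As the placement is
free, $\intr(Q+x)$ misses the hyperplane of $F_1$. This interior is connected and
contains $\intr(Q_j+x)$. Hence $Q+x$ lies in the halfspace
$\{u\mid\nu\cdot(u-g)\ge0\}$.

Do this for three distinct obstacles. Two of the three normals, $\nu$ and $\nu'$,
satisfy $\nu\cdot\nu'\ge-1/2$. The corresponding points $g$ and $g'$ lie in both
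halfspaces, and $|g-g'|\le1$. If $\nu=\nu'$ then the two hyperplanes coincide, and
$g'$ lies in both obstacles. Otherwise the halfspaces intersect in a wedge of angle
at least $\pi/3$, with $g$ and $g'$ on its two sides. By the law of cosines, the
point of the ridge of this wedge that is nearest to $g$ is within $2/\sqrt3$ of
$g$. It is therefore within $3$ of both $g$ and $g'$, so it lies in both
obstacles. Either case contradicts disjointness.
\end{proof}

\paragraph{Planar sections.}
Let $H\subset\reals^d$ be a two-dimensional linear subspace, and let $\gamma>0$. We
call $H$ \emph{$\gamma$-transversal} to a convex polytope $B$ if the following
holds for every two linearly independent facet normals $\nu,\nu'$ of $B$: the
orthogonal projection $\pi$ onto the plane spanned by $\nu$ and $\nu'$ satisfies
$|\pi u|\ge\gamma|u|$ for all $u\in H$.

In this case, for each translate $\Pi$ of $H$, we regard $B\cap\Pi$ as an object.
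Its side lines are the intersections of $\Pi$ with the facet hyperplanes of $B$.
Its corners are the points where $\Pi$ meets the intersection of two nonparallel
facet hyperplanes. Transversality ensures that these are indeed lines and points.

\begin{lemma}\label{lem:fat}
Let $H$ be $\gamma$-transversal to $B=B_{ij}$, and let $\Pi$ be a translate of $H$.
Every chord of $B\cap\Pi$ of length less than $\rho/2$ either consists of a single
corner, or is seen at an angle of at least $\gamma\rho/2$ from a corner that is not
on its line.
\end{lemma}

\begin{proof}
Let $zz'$ be the chord. Its line leaves $B$ through a facet at $z$ in one
direction, and through a facet at $z'$ in the other. Let $\nu$ and $\nu'$ be the
outer unit normals of these facets. They have opposite signs on the direction of
the line, so $\nu\ne\nu'$.

The polytope $B$ contains a translate of $-Q_j$ that contains $z$. So it contains a
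ball of radius $\rho$ whose center $o$ satisfies $|z-o|\le1$. Then
$\nu\cdot(z-o)\ge\rho$ and $\nu'\cdot(z-o)\ge\rho-|z-z'|>0$, which gives
$|\nu+\nu'|\ge\rho$. In particular, the two facets define a corner $a$. If $z=z'$
then $a=z$. Otherwise $a$ is not on the line $zz'$, and $z,z'$ lie on the two rays
that bound the wedge cut out of $\Pi$ by the two facet halfspaces.

Let $e$ and $e'$ be the unit directions of these rays, and let $\psi$ be the angle
between them. The vectors $\pi e$ and $\pi e'$ span the rays that bound the planar
wedge $\{u\mid\nu\cdot u\le0,\ \nu'\cdot u\le0\}$. Hence
\[
\rho\le|\nu+\nu'|=\left|\frac{\pi e}{|\pi e|}-\frac{\pi e'}{|\pi e'|}\right|
\le\frac{2|e-e'|}{\gamma}\le\frac{2\psi}{\gamma}.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:moving}
In the setting above, let $c_0$ be a constant. The number of distinct contact sets
of free placements whose size is between $3$ and $c_0$ is $O(n^{m+d-1+\eps})$, for
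any $\eps>0$.
\end{theorem}

\begin{proof}
Choose a free placement $(y,x)$ for each such contact set. At most $bc_0$ of the
polytopes $B_{ij}$ contain $x$, and they have $O(1)$ pairs of facets in total.

For a uniformly random $H$ and a fixed pair of independent normals, the
probability that the transversality condition fails tends to $0$ with $\gamma$. By
rotational invariance, this probability does not depend on the pair. So, for a
small enough constant $\gamma$, some $H$ is $2\gamma$-transversal to all the
polytopes that contain $x$. A subspace close enough to this one is
$\gamma$-transversal to them, so it can be taken from a fixed finite net of
subspaces. It thus suffices to count the placements that use one given $H$.

Let $t=(y,z)$ range over $\reals^m\times H^\perp$, a space of dimension $k=m+d-2$.
Define $P_{ij}(t)$ to be the object $B_{ij}(y)\cap(z+H)$ if $H$ is
$\gamma$-transversal to $B_{ij}(y)$. Otherwise let it be empty, with no corners or
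side lines. Identify $z+H$ with $\reals^2$ and scale by $2/\rho$. Labeling corners
and side lines in lexicographic order makes them semi-algebraic in $t$. By
Lemma~\ref{lem:fat}, we obtain a kinetic family of $bn$ fat objects.

A chosen placement gives a time $t$ and a point $v$, the image of $x$. The objects
that contain $v$ correspond exactly to the polytopes $B_{ij}$ that contain $x$, so
they determine the contact set. Conditions (C1) and (C2) hold for a suitable
constant $c$. By Lemma~\ref{lem:ridge}, $x$ is within distance $4$ of a ridge of
one of these polytopes. By transversality, the corner defined by the two facets at
this ridge is within $4/\gamma$ of $x$. So (C3) holds with $D=8/(\gamma\rho)$, and
$(t,v)$ is an event. Theorem~\ref{thm:kinetic} completes the proof.
\end{proof}

The group $SO(d)$ is covered by finitely many images of $\reals^m$, with
$m=d(d-1)/2$, under rational maps $y\mapsto R(y)$: take the Cayley transform,
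composed with finitely many fixed rotations. We apply Theorem~\ref{thm:moving} to
$A_i(y)=R(y)^{-1}A_i$, with $c_0=m+d$. There are only $O(n^2)$ contact sets of size
less than $3$, and we obtain the following result.

\begin{cor}\label{cor:rigid}
Let $Q$ be a fixed solid that translates and rotates in $\reals^d$, $d\ge2$, among
$n$ pairwise disjoint convex polytopes with $O(1)$ vertices each, and put
$f=d(d+1)/2$. Its free placements have $O(n^{f-1+\eps})$ distinct contact sets of
size at most $f$, for any $\eps>0$. In particular, in general position, the free
space of a solid in $\reals^3$ has complexity $O(n^{5+\eps})$.
\end{cor}

\noindent\textbf{Remark.}
(i) If $Q$ is convex, we may first apply a linear map to the frame of $Q$. By
John's theorem this makes $\rho$ depend only on $d$, and it does not affect the
complexity of the motion of the obstacles. So the constant depends on $Q$ only
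through the number of its facets.

\smallskip
\noindent
(ii) A general polyhedral scene, given as a simplicial complex with $n$ simplices,
reduces to our setting. Let a contact set consist of the simplices whose relative
interiors are touched, and choose one placement for each contact set. Shrinking
every simplex slightly toward its centroid makes the simplices pairwise disjoint,
and preserves the contact sets of these finitely many placements.

\subsection{The lower bound}

The construction places a row of obstacles near each of five edges of $Q$. Rows of
this kind have been used to produce grids of holes in unions of translates; see,
e.g.,~\cite[Section~2]{ACDG}. Here four of the rows act independently along four
degrees of freedom, and the fifth occupies the remaining two.

\begin{theorem}\label{thm:lower}
There is a convex polytope $Q\subset\reals^3$ with ten facets such that, for every
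$n$, some set of $n$ point obstacles in general position gives a free space with
$\Omega(n^5)$ vertices.
\end{theorem}

\begin{proof}
Write $u(\phi)=(\cos\phi,\sin\phi,0)$. For $j=1,2,3$, put $c_j=u_j=u(10^\circ j)$
and $f_j=(0,0,1)$. Put $u_4=u(-20^\circ)$, $c_4=u_4/\cos10^\circ$, and
$f_4=\tan10^\circ\cdot u(70^\circ)$. Let $\nu_j^\pm=u_j\pm f_j$ for $j=1,\dots,4$,
and let $c_0=0$ and $\nu_0^\pm=(-1,\pm1,0)$. Define
\[
Q=\{z\mid\nu_j^\pm\cdot(z-c_j)\le0\ \text{ for } j=0,\dots,4\}.
\]
The normals $\nu_4^\pm$ are positive multiples of $u(-10^\circ)$ and $u(-30^\circ)$.
It follows that $Q$ is bounded, that it contains $(1/2,0,0)$ in its interior, and
that each $c_j$ satisfies strictly all the inequalities except its own two. So
$c_j$ lies in the relative interior of an edge of $Q$.

Let $\mu>0$ be small. For $(\tau,\omega)$ in a bounded subset of $\reals^6$,
consider the placement that rotates $Q$ by the rotation vector $\mu\omega$ and then
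translates it by $\mu\tau$. In the frame of $Q$, an obstacle at $c_j+\mu q$ is
located at $c_j+\mu(q-\tau-\omega\times c_j)+O(\mu^2)$. Its two \emph{slacks} are
the values of $\nu_j^\pm\cdot(z-c_j)/\mu$ at this location. They extend smoothly to
$\mu=0$, where they equal
\[
\nu_j^\pm\cdot q-\nu_j^\pm\cdot(\tau+\omega\times c_j).
\]
For small $\mu$, the obstacle is in the interior of the placement if both slacks
are negative, and it is outside the placement if one of them is positive.

Put $X=\nu_0^+\cdot\tau$ and $Y=\nu_0^-\cdot\tau$. For $j=1,\dots,4$, put
$\lambda_j=u_j\cdot\tau$ and $\varphi_j=f_j\cdot(\tau+\omega\times c_j)$. Each
$\lambda_j$ is a linear function of $X$ and $Y$. Since $c_j$ is parallel to $u_j$,
we have $\nu_j^\pm\cdot(\tau+\omega\times c_j)=\lambda_j\pm\varphi_j$.

The functions $X,Y,\varphi_1,\dots,\varphi_4$ are linear coordinates on $\reals^6$.
Indeed, suppose that they all vanish. From $X=Y=0$ we get $\tau_1=\tau_2=0$. The
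points $c_1,c_2,c_3$ are not collinear, so $\varphi_1=\varphi_2=\varphi_3=0$ gives
$\tau_3=\omega_1=\omega_2=0$. Finally, $\varphi_4=0$ gives $\omega_3=0$.

Let $h=\lfloor n/5\rfloor$. Choose $\delta>0$ so small that $|\lambda_j|<1/8$
whenever $|X|,|Y|\le h\delta$. For $i=1,\dots,h$, place one obstacle near each
$c_j$, choosing $q$ so that its slacks at $\mu=0$ are
\[
i\delta-X\ \text{ and }\ -i\delta-Y\quad(j=0),\qquad\qquad
-\tfrac14-\lambda_j\pm(i-\varphi_j)\quad(j=1,\dots,4).
\]
This is possible because $\nu_j^+$ and $\nu_j^-$ are linearly independent. Any
remaining obstacles are placed far away. For $1\le i_0<h$ and
$1\le i_1,\dots,i_4\le h$, consider the point
\[
X=(i_0+1)\delta,\qquad Y=-i_0\delta,\qquad\varphi_j=i_j+\tfrac14+\lambda_j .
\]
At this point, obstacles $i_0$ and $i_0+1$ of row $0$,and obstacle $i_j$ of row $j$ for $j=1,\dots,4$, each have one zero slack and one
negative slack. Every other obstacle has a positive slack. The six vanishing slacks
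have linear parts $-X$, $-Y$, and $\varphi_j-\lambda_j$, which are linearly
independent.

By the implicit function theorem, for all small enough $\mu>0$ each of these
finitely many points gives a vertex of the free space that touches exactly these
six obstacles. This yields $(h-1)h^4$ vertices. They persist under a small
perturbation of the obstacles, which puts the obstacles in general position.
\end{proof}

\section{Conclusion}
\label{sec:concl}

We have shown that the free space of a fixed polyhedral solid, moving rigidly among
$n$ disjoint obstacles in $\reals^3$, has complexity $O(n^{5+\eps})$, and that the
exponent $5$ cannot be lowered, even for a convex solid among points. Convexity of
the solid plays no role in the upper bound. What matters is that the solid is thick
at some fixed scale, so that an obstacle can forbid a short interval of
translations only near a corner.

Several questions remain. The factor $n^\eps$ comes from
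Lemma~\ref{lem:restrict}, and we do not know whether it can be replaced by a
polylogarithmic one. We have not tried to optimize the dependence on the number of
facets of $Q$ or on $\rho$, and we have not proved a matching lower bound for
$d\ge4$. Finally, our result is combinatorial. It is natural to ask for an
algorithm that constructs the free space, or plans a motion in it, in
$O(n^{5+\eps})$ time.

\begin{thebibliography}{99}
\small

\bibitem{AES}
P.~K. Agarwal, E.~Ezra, and M.~Sharir,
Nearly-tight bounds for vertical decomposition in three and four dimensions,
arXiv:2605.09234, 2026.

\bibitem{AKRS}
P.~K. Agarwal, H.~Kaplan, N.~Rubin, and M.~Sharir,
Kinetic Voronoi diagrams and Delaunay triangulations under polygonal distance
functions, arXiv:1404.4851, 2014.

\bibitem{ASS}
P.~K. Agarwal, O.~Schwarzkopf, and M.~Sharir,
The overlay of lower envelopes and its applications,
\emph{Discrete Comput. Geom.} 15 (1996).

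\bibitem{ABES}
B.~Aronov, M.~de Berg, E.~Ezra, and M.~Sharir,
Improved bounds for the union of locally fat objects in the plane,
\emph{SIAM J. Comput.} 43 (2014).

\bibitem{ACDG}
B.~Aronov, O.~Cheong, M.~G. Dobbins, and X.~Goaoc,
The number of holes in the union of translates of a convex set in three dimensions,
arXiv:1502.01779, 2015.

\bibitem{AEKS}
B.~Aronov, A.~Efrat, V.~Koltun, and M.~Sharir,
On the union of $\kappa$-round objects in three and four dimensions,
\emph{Discrete Comput. Geom.} 36 (2006).

\bibitem{AS}
B.~Aronov and M.~Sharir,
On translational motion planning of a convex polyhedron in 3-space,
\emph{SIAM J. Comput.} 26 (1997).

\bibitem{BB}
S.~Barone and S.~Basu,
Refined bounds on the number of connected components of sign conditions on a variety,
\emph{Discrete Comput. Geom.} 47 (2012).

\bibitem{Ba}
S.~Basu,
The combinatorial and topological complexity of a single cell,
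\emph{Discrete Comput. Geom.} 29 (2003).

\bibitem{BPR}
S.~Basu, R.~Pollack, and M.-F. Roy,
\emph{Algorithms in Real Algebraic Geometry}, 2nd ed., Springer, 2006.

\bibitem{Ch}
L.~P. Chew,
Near-quadratic bounds for the $L_1$ Voronoi diagram of moving points,
\emph{Comput. Geom. Theory Appl.} 7 (1997).

\bibitem{ERS}
A.~Efrat, G.~Rote, and M.~Sharir,
On the union of fat wedges and separating a collection of segments by a line,
\emph{Comput. Geom. Theory Appl.} 3 (1993).

\bibitem{ES}
E.~Ezra and M.~Sharir,
On the union of fat tetrahedra in three dimensions,
\emph{J. ACM} 57 (2009).

\bibitem{GK}
L.~Guth and N.~H. Katz,
On the Erd\H{o}s distinct distances problem in the plane,
\emph{Ann. of Math.} 181 (2015).

\bibitem{HOS}
D.~Halperin, M.~H. Overmars, and M.~Sharir,
Efficient motion planning for an L-shaped object,
\emph{SIAM J. Comput.} 21 (1992).

\bibitem{HS}
D.~Halperin and M.~Sharir,
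Almost tight upper bounds for the single cell and zone problems in three dimensions,
\emph{Discrete Comput. Geom.} 14 (1995).

\bibitem{KO}
Y.~Ke and J.~O'Rourke,
Lower bounds on moving a ladder in two and three dimensions,
\emph{Discrete Comput. Geom.} 3 (1988).

\bibitem{KLPS}
K.~Kedem, R.~Livne, J.~Pach, and M.~Sharir,
On the union of Jordan regions and collision-free translational motion amidst
polygonal obstacles, \emph{Discrete Comput. Geom.} 1 (1986).

\bibitem{Ko}
V.~Koltun,
Pianos are not flat: rigid motion planning in three dimensions,
\emph{Proc. 16th ACM-SIAM Sympos. Discrete Algorithms}, 2005.

\bibitem{KS}
V.~Koltun and M.~Sharir,
The partition technique for overlays of envelopes,
\emph{SIAM J. Comput.} 32 (2003).

\bibitem{LS}
D.~Leven and M.~Sharir,
On the number of critical free contacts of a convex polygonal object moving in
two-dimensional polygonal space, \emph{Discrete Comput. Geom.} 2 (1987).

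\bibitem{Ma}
J.~Matou\v{s}ek,
Reporting points in halfspaces,
\emph{Comput. Geom. Theory Appl.} 2 (1992).

\bibitem{SS}
J.~T. Schwartz and M.~Sharir,
On the ``piano movers'' problem II: General techniques for computing topological
properties of real algebraic manifolds, \emph{Adv. Appl. Math.} 4 (1983).

\bibitem{SA}
M.~Sharir and P.~K. Agarwal,
\emph{Davenport--Schinzel Sequences and Their Geometric Applications},
Cambridge University Press, 1995.

\bibitem{ST}
J.~Solymosi and T.~Tao,
An incidence theorem in higher dimensions,
\emph{Discrete Comput. Geom.} 48 (2012).

\bibitem{SHO}
A.~F. van der Stappen, D.~Halperin, and M.~H. Overmars,
The complexity of the free space for a robot moving amidst fat obstacles,
\emph{Comput. Geom. Theory Appl.} 3 (1993).

\end{thebibliography}

\end{document}
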